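# An energy identity for convex billiards and the Birkhoff–Poritsky conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *table* is a closed convex $C^2$ curve $\gamma$ of positive curvature. Its billiard map $T$ acts on the cylinder $\mathbf A$ of oriented lines crossing $\gamma$ and preserves an area $\mu$. We write $\delta\in(0,\pi)$ for the angle of reflection. An *invariant curve* is a $T$-invariant simple closed curve winding once around $\mathbf A$. A region is *foliated* if it is a disjoint union of invariant curves.

### Known results

**Theorem BM** (Bialy–Mironov [BM]). *Let $\gamma$ be a centrally symmetric table with an invariant curve $\alpha$ of rotation number $1/4$ consisting of 4-periodic points. If the whole region between $\alpha$ and the boundary $\{\delta=0\}$ is foliated, then $\gamma$ is an ellipse.*

For $C^\infty$ tables, two preprints of September 2026 go much further.

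**Theorem O** (OpenAI [O1, Theorem 1.1], using [O2]). *Let $\gamma$ be a $C^\infty$ table. Suppose that an invariant open annulus containing some collar $\{0<\delta<\eta\}$ is the image of $S^1\times(0,1)$ under a homeomorphism taking each $S^1\times\{c\}$ to an invariant curve. Then $\gamma$ is an ellipse.*

The proof of Theorem O starts from bounds on many derivatives of the curvature, so it does not cover the $C^2$ tables of Theorem BM. Both theorems need the foliation to reach the boundary.

Away from the boundary, Huang [Hua] proves rigidity from any interval of rational caustics, for small and sufficiently smooth perturbations of a noncircular ellipse. Bialy [B2] characterizes circles, in the setting of Theorem BM, using the whole region between rotation numbers $1/4$ and $3/4$. Innami [I] characterizes ellipses by convex caustics with rotation numbers tending to $1/2$.

### New results

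We improve Theorem BM in two directions. First, the foliation need not reach the boundary.

**Theorem A.** *Let $\gamma$ be a centrally symmetric table with an invariant curve $\alpha$ of rotation number $1/4$ consisting of 4-periodic points. Let $\beta_0$ be any invariant curve contained in $\{\delta\le 1/30\}$. If the annulus between $\beta_0$ and $\alpha$ is foliated, then $\gamma$ is an ellipse.*

This contains Theorem BM: take for $\beta_0$ a leaf close to the boundary. Nothing is assumed below $\beta_0$, and the table need not be close to an ellipse. The constant $1/30$ is absolute and not optimized. Theorem A is not covered by Theorem O, even for analytic tables.

Second, invariant curves force regularity. Let $\mathcal M\subset\mathbf A$ be the set of locally maximizing orbits, defined in §2. It contains every invariant curve. Put
$$\nu(\varepsilon)=\varepsilon^{-2}\mu\big(\{\delta<\varepsilon\}\setminus\mathcal M\big).$$
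The collar $\{\delta<\varepsilon\}$ has area comparable to $\varepsilon^2$. Thus, up to a constant, $\nu(\varepsilon)$ is at most the proportion of the collar not covered by invariant curves. The following is a converse to Lazutkin's theorem.

**Theorem B.** *If a table satisfies $\nu(\varepsilon)=O(\varepsilon^{2s})$ for some $s>0$, then its radius of curvature, as a function of the normal angle, lies in $H^{s'}$ for every $s'<s$. If this holds for all $s$, the table is $C^\infty$.*

Combining this with Theorem O, we remove both the symmetry and the curve $\alpha$ from Theorem BM, with no additional smoothness.

**Theorem C.**

1. *A $C^2$ table with $\nu(\varepsilon)=0$ for some $\varepsilon>0$ is an ellipse. In particular this holds if almost every point of some collar lies on an invariant curve.*
2. *A strictly convex closed $C^1$ curve that is the limit of a continuous one-parameter family of its convex caustics is an ellipse.*

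Theorems A and B are independent of [O1, O2]. Theorem C uses Theorem O as a quoted result, which we do not reprove. The common tool is a discrete analogue of the Mukhometov–Pestov identity of integral geometry.

## 2. The energy identity

Let $h$ be the support function of $\gamma$ and $\rho=h+h''>0$. A line has coordinates $(p,\varphi)$, its signed distance from the origin and its normal angle, and $d\mu=dp\,d\varphi$. For $\delta$ of either sign put
$$\ell^h(\psi,\delta)=\big(h(\psi)\cos\delta+h'(\psi)\sin\delta,\ \psi+\delta\big).$$
This line satisfies
$$h(\varphi)-p=\int_0^\delta\rho(\psi+z)\sin(\delta-z)\,dz.\tag{1}$$
The billiard map sends $\ell^h(\psi,-\delta)$ to $\ell^h(\psi,\delta)$. We use $(\psi,\delta)$ as coordinates of the incoming line, and also $q=\psi-\delta$, $q_1=\psi+\delta$.

By [BM, §2], $S(q,q_1)=2h(\psi)\sin\delta$ generates $T$. That is, $p=-S_1$ and $p_1=S_2$. Moreover
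$$S_{11},\,S_{22}=\tfrac12(h''-h)\sin\delta\mp h'\cos\delta,\qquad S_{12}=\tfrac12\rho\sin\delta>0,\qquad d\mu=S_{12}\,dq\,dq_1 .$$

As in [BT], an orbit $(q_j)$ is *locally maximizing* if
$$\sum_j\big(S_{11}u_j^2+2S_{12}u_ju_{j+1}+S_{22}u_{j+1}^2\big)\le0\tag{2}$$
for all finitely supported sequences $(u_j)$, the derivatives being taken at $(q_j,q_{j+1})$. The set $\mathcal M$ of such orbits is closed and invariant.

We use two standard facts of Birkhoff and Aubry–Mather theory (see [Ba] and [BM, §§3–4]).

- **(F1)** An invariant curve is a Lipschitz graph over $\varphi$ and lies in $\mathcal M$.
- **(F2)** If an invariant curve has irrational rotation number, or consists of periodic points, no other invariant curve has the same rotation number.

On an invariant curve, $q_1=\phi(q)$ for an increasing homeomorphism $\phi$ of $\mathbb R$. Hence the curve is also a graph $\delta=b(\psi)$ with $|b'|\le1$. The maps $\phi$ of disjoint invariant curves are strictly ordered.

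For a $C^1$ function $F(p,\varphi)$ with bounded gradient, put
$$G=F\circ T-F,\qquad u=F_p,\qquad \tilde u=u\circ T,\qquad Q=S_{11}u^2+2S_{12}u\tilde u+S_{22}\tilde u^2 .$$

**Lemma 1.** *Let $\mathcal U$ be the annulus between two disjoint invariant curves. Then*
$$\frac12\iint_{\mathcal U}(G_\psi^2-G_\delta^2)\,d\psi\,d\delta+\int_{\partial\mathcal U}F\,dG=\int_{\mathcal U}Q\,d\mu .\tag{3}$$
*If $dF$ has compact support in $\mathbf A$, this holds for $\mathcal U=\mathbf A$ with no boundary term. Moreover, $\int_{\mathcal E}Q\,d\mu\le0$ for every measurable invariant set $\mathcal E\subset\mathcal M$.*

*Proof.* Let $z=F_\varphi$, and let a tilde denote composition with $T$. In the coordinates $(q,q_1)$,
$$F_q=z-uS_{11},\quad F_{q_1}=-uS_{12},\quad \tilde F_q=\tilde uS_{12},\quad \tilde F_{q_1}=\tilde z+\tilde uS_{22}.$$
Therefore
$$G_qG_{q_1}+(F_q\tilde F_{q_1}-F_{q_1}\tilde F_q)=\tilde F_q\tilde F_{q_1}+F_qF_{q_1}-2\tilde F_qF_{q_1}=S_{12}(Q+\tilde u\tilde z-uz).$$
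Integrate against $dq\,dq_1=2\,d\psi\,d\delta$. The term $\tilde u\tilde z-uz$ drops out by invariance of $\mu$. We have $G_qG_{q_1}=\frac14(G_\psi^2-G_\delta^2)$, and Stokes' formula applied to $dF\wedge d\tilde F=dF\wedge dG$ gives (3).

The last assertion is Hopf's averaging argument (cf. [B1]). Put $u_j=u\circ T^j$ for $1\le j\le n$, and $u_j=0$ otherwise. Integrating (2) over $\mathcal E$ gives $(n-1)\int_{\mathcal E}Q\,d\mu+O(1)\le0$. Let $n\to\infty$. ∎

**Corollary 2.** *If $dF$ has compact support in $\mathbf A$ and $u,\tilde u$ vanish for $\delta\ge\varepsilon$, then*
$$\iint_{\mathbf A}(G_\psi^2-G_\delta^2)\,d\psi\,d\delta\le C_\gamma\,\varepsilon^3\nu(\varepsilon)\|F_p\|_\infty^2 .$$

*Proof.* The left side is at most $2\int_{\mathbf A\setminus\mathcal M}Q\,d\mu$. By invariance we may add $h'(q)u^2-h'(q_1)\tilde u^2$ to $Q$. The resulting coefficients $S_{11}+h'(q)$, $S_{12}$ and $S_{22}-h'(q_1)$ are all $O(\delta)$. ∎

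## 3. Proof of Theorem A

Place the origin at the center, and let $\iota(p,\varphi)=(p,\varphi+\pi)$. Write $\alpha=\{\delta=d(\psi)\}$. By [BM, Theorem 4.1], $T^2=\iota$ on $\alpha$, and
$$0<d<\tfrac\pi2,\qquad d(\psi+\tfrac\pi2)=\tfrac\pi2-d(\psi),\qquad h^2(\psi)+h^2(\psi+\tfrac\pi2)=\text{const}.\tag{4}$$

**Step 1: a periodic curve with small angles.** Let $\phi_0$ be the map of $\beta_0$ and $\omega$ its rotation number, so $0<\omega\le1/(30\pi)$. Choose an even $n$ with $\frac1{n+2}\le\omega<\frac1n$. Then $n>4$.

We have $q_n<q+2\pi$ on $\beta_0$ and $q_n>q+2\pi$ on $\alpha$. So each segment $\{\varphi=q\}$ between them contains a point with $q_n=q+2\pi$. This point lies on an invariant graph and is therefore periodic. It is unique, because the maps of distinct leaves are strictly ordered. These points form a compact invariant graph, that is, an invariant curve $\beta=\{\delta=b(\psi)\}$. Its map satisfies $\phi>\phi_0$ and $\phi^n(q)=q+2\pi$.

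If $\phi(q)>\phi_0^4(q)$ for some $q$, then $q+2\pi=\phi^n(q)>\phi_0^{n+3}(q)$. This gives $\omega\le\frac1{n+3}$, a contradiction. Hence $\phi\le\phi_0^4$, and
$$b\le b_0:=2/15 .$$
By (F2), $\iota\beta=\beta$. So $\phi^{n/2}-\pi$ is an increasing involution of $\mathbb R$, hence the identity. Thus $T^{n/2}=\iota$ on $\beta$.

**Step 2: the test function.** By (4), the nonconstant Fourier modes of $h^2$ have frequencies $k\equiv2\pmod 4$. Let $f$ be the part of $h^2$ with frequencies $0,\pm2$, and set
$$v=(h^2-f)',\qquad I=\int_0^{2\pi}v'^2\,d\psi .$$
The frequencies of $v$ are $\pm6,\pm10,\dots$. Parseval and Cauchy–Schwarz give
$$\int_0^{2\pi} v^2\,d\psi\le \frac I{36},\qquad \|v\|_\infty^2\le\frac12\Big(\frac{\pi^2}8-1\Big)\frac I{2\pi}\le(0.35)^2\frac I{2\pi}.\tag{5}$$
Take $F=p^2-f(\varphi)$, which is $\iota$-invariant. Since $f(\psi+\delta)-f(\psi-\delta)=f'(\psi)\sin2\delta$, we get
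$$G=v(\psi)\sin2\delta .$$

On $\alpha$ we have $F\circ T^2=F$. Changing variables by $T$ gives $\oint_\alpha F\,d\tilde F=\oint_\alpha\tilde F\,dF=-\oint_\alpha F\,d\tilde F$, so $\oint_\alpha F\,dG=0$. Lemma 1 on the annulus between $\beta$ and $\alpha$ now yields
$$\iint_{b<\delta<d}\big(v'^2\sin^22\delta-4v^2\cos^22\delta\big)\,d\psi\,d\delta\le2\Big|\oint_\beta F\,dG\Big|.\tag{6}$$

**Step 3: the left side.** The map $(\psi,\delta)\mapsto(\psi+\frac\pi2,\frac\pi2-\delta)$ preserves the integrand. By (4) it exchanges $\{0<\delta<d\}$ and $\{d<\delta<\frac\pi2\}$. So the integral over $\{0<\delta<d\}$ equals
$$\frac\pi8\int_0^{2\pi}(v'^2-4v^2)\,d\psi\ge\frac\pi9I.$$
The integral over $\{0<\delta<b\}$ is at most $\frac43b_0^3I$. Hence the left side of (6) is at least $0.345\,I$.

**Step 4: the right side.** Along an orbit on $\beta$, the values of $F$ have period $n/2$, and the numbers $2\delta$ sum to $\pi$ over this period. So the total variation of $F$ around the cycle is at most $\pi\|v\|_\infty$, and its oscillation is at most half of that.

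Let $\bar F$ be the average of the maximum and the minimum of $F$ on the orbit. It is a continuous invariant function on $\beta$, and $|F-\bar F|\le\frac\pi4\|v\|_\infty$. Invariance gives $\oint_\beta\bar F\,dG=0$. Since $|b'|\le1$,
$$\oint_\beta|dG|\le\int_0^{2\pi}(2b_0|v'|+2|v|)\,d\psi\le\big(2b_0+\tfrac13\big)\sqrt{2\pi I}=0.6\sqrt{2\pi I}.$$
By (5), the right side of (6) is at most $\frac\pi2\cdot0.35\cdot0.6\,I\le0.33\,I$.

Thus $I=0$ and $h^2=f$. So $h^2$ is a positive quadratic form in $(\cos\psi,\sin\psi)$, and $\gamma$ is an ellipse. ∎

## 4. Proof of Theorem B

We apply Corollary 2 to a function of an approximate first integral of a smoothed table, plus a corrector. The resulting inequality bounds the high frequencies of $\rho$ by a small multiple of the lower ones.

### 4.1 An approximate integral with a tame error

Formal integrals near the boundary are classical [L, MM]. We need an error bound that is linear in a Sobolev norm of the radius of curvature. For any smooth positive $2\pi$-periodic function $\sigma$, put
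$$y_\sigma(\psi,\delta)=2\int_0^\delta\sigma(\psi+z)\sin(\delta-z)\,dz=\sigma\delta^2+\tfrac13\sigma'\delta^3+\cdots .$$
Let $\mathcal P_k$ be the space of finite sums of expressions $c(\sigma)\sigma^{(i_1)}\cdots\sigma^{(i_l)}$ with $c\in C^\infty(0,\infty)$ and $i_1+\dots+i_l\le k$.

**Lemma 3.** *Let $m=2n\ge2$. There are $a_j\in\mathcal P_{2j-2}$, with $a_1=\sigma^{-1/3}$, having the following property. Put*
$$J(\varphi,y)=\sum_{j=1}^na_j(\varphi)y^j,\qquad \mathcal J(\psi,\delta)=J(\psi+\delta,y_\sigma(\psi,\delta)),\qquad R=\mathcal J(\psi,\delta)-\mathcal J(\psi,-\delta).$$
*Then, for $0<\delta\le1$ and with norms in $L^2(d\psi)$,*
$$\|R\|_2+\delta\|R_\psi\|_2+\delta\|R_\delta\|_2\le C\delta^{m+2}\|\sigma\|_{H^m}.\tag{7}$$
*The constant depends only on $m$ and on positive upper and lower bounds for $\sigma$.*

*Proof.* We first arrange $R=O(\delta^{2n+3})$ for every $\sigma$. The coefficient of $\delta^i$ in $\mathcal J$ always lies in $\mathcal P_{i-2}$. For $n=1$ we have $\mathcal J=\sigma^{2/3}\delta^2+O(\delta^4)$, as required.

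Suppose $a_1,\dots,a_{j-1}$ are chosen and the odd part of $\mathcal J$ is $e\,\delta^{2j+1}+\cdots$, with $e\in\mathcal P_{2j-1}$. Adding $c(\varphi)(\sigma^{-1/3}y)^j$ to $J$ changes $e$ by $c'\sigma^{2j/3}$ and creates no lower odd term. So it suffices to show that $P=e\,\sigma^{-2j/3}$ is the derivative of an element of $\mathcal P_{2j-2}$.

The map $(\psi,\delta)\mapsto(\psi+\delta,y_\sigma)$ has Jacobian $2\sigma(\psi)\sin\delta$. For small $\eta>0$, define $\delta_\pm(\psi)>0$ by $\mathcal J(\psi,\pm\delta_\pm)=\eta^2$. Compute the area of the region $\{0<J<\eta^2\}$ adjacent to $y=0$, once with positive and once with negative $\delta$. This gives
$$\int\sigma(\cos\delta_--\cos\delta_+)\,d\psi=0.$$
Here $\delta_\pm=\sigma^{-1/3}\eta+O(\eta^2)$ and $\delta_+-\delta_-=-\sigma^{-2/3}P\eta^{2j}+o(\eta^{2j})$. Hence $\int P\,d\psi=0$ for every positive periodic $\sigma$.

It follows that $P[1]=0$. It also follows that the Euler–Lagrange expression $\sum_i(-\partial)^iP_i$ vanishes, where $P_i=\partial P/\partial\sigma^{(i)}\in\mathcal P_{2j-1-i}$. With $\sigma_z=1+z(\sigma-1)$ we obtain
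$$P[\sigma]=\int_0^1\sum_iP_i[\sigma_z](\sigma-1)^{(i)}dz=\partial\int_0^1\sum_{0\le l<i}\big((-\partial)^lP_i\big)[\sigma_z]\,(\sigma-1)^{(i-1-l)}dz .$$
The last integral lies in $\mathcal P_{2j-2}$. This completes the induction.

To prove (7), write $\mathcal J=\sum_j\delta^{2j}A_j$, where
$$A_j=a_j(\psi+\delta)\Big(2\int_0^1\sigma(\psi+z\delta)\frac{\sin((1-z)\delta)}\delta\,dz\Big)^j .$$
A derivative of $A_j$ of order at most $m+2-2j$ is a sum of averages of products of two kinds of factors: bounded functions, and translates of derivatives of $\sigma$ of total order at most $m$. Hölder's inequality and the Gagliardo–Nirenberg inequality
$$\|\sigma^{(i)}\|_{L^{2m/i}}\le C\|\sigma\|_\infty^{1-i/m}\|\sigma\|_{H^m}^{i/m}$$
bound its $L^2(d\psi)$ norm by $C\|\sigma\|_{H^m}$.

Now apply Taylor's formula in $\delta$ to the $A_j$ and their first derivatives. In $L^2$, $\mathcal J$ differs from its Taylor polynomial of degree $m+1$ by at most $C|\delta|^{m+2}\|\sigma\|_{H^m}$. Likewise, $\mathcal J_\psi$ and $\mathcal J_\delta$ differ from their Taylor polynomials of degree $m$ by at most $C|\delta|^{m+1}\|\sigma\|_{H^m}$. The polynomials cancel in $R$, $R_\psi$ and $R_\delta$. ∎

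### 4.2 The symbol of the corrector

Fix a nonzero $w\in C_c^\infty((1,2))$ with $w\ge0$.

**Lemma 4.** *There are constants $\xi_1,c_0>0$, $t_0\in(0,1)$ and a smooth real function $\lambda(t,\xi)$, even in $\xi$ and supported in $t_0\le t\le4$, such that:*

1. *$\lambda=0$ for $|\xi|\le\pi/2$, and $\lambda=w(t)$ for $|\xi|\ge\xi_1$;*
2. *$B(t,\xi)=\xi\,(w(t)-\lambda(t,\xi))/\sin(\xi t)$ extends to a smooth compactly supported function;*
3. *$\int(\xi^2\lambda^2-\lambda_t^2)\,dt$ is nonnegative for all $\xi$, and at least $c_0\xi^2$ for $|\xi|\ge\xi_1$.*

*Proof.* Choose an even $\theta\in C_c^\infty((-\pi,\pi))$, nonincreasing on $[0,\pi)$, with $\theta(0)=1$ and $\int\theta'^2\le\int\theta^2$. A suitable $H^1$-approximation of $\cos(z/2)$ will do. For $\xi>0$ put
$$\lambda^0(t,\xi)=\sum_{j\ge1}w(j\pi/\xi)\,\theta(\xi t-j\pi).$$
This vanishes for $\xi\le\pi/2$ and equals $w(t)$ whenever $\xi t\in\pi\mathbb Z$.

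Let $[u_1,u_2]=\int(\xi^2u_1u_2-u_1'u_2')\,dt$. Any two terms of the sum pair nonnegatively. For equal terms this is the choice of $\theta$. Adjacent terms have derivatives of opposite signs where they overlap, and other pairs have disjoint supports. So $[\lambda^0,\lambda^0]\ge0$.

The function $\lambda^0$ is uniformly bounded, and $\int\lambda^0w\,dt\to\pi^{-1}\int\theta\int w^2>0$ as $\xi\to\infty$. So for $\xi_1$ large and $\xi\ge\xi_1/2$,
$$[\lambda^0,w]=\int\lambda^0(\xi^2w+w'')\,dt\ge0,\qquad [w,w]\ge c_0\xi^2.$$
Take $\lambda=(1-\zeta)\lambda^0+\zeta w$, where $\zeta(\xi)$ increases smoothly from $0$ to $1$ on $[\xi_1/2,\xi_1]$, and extend evenly. Properties 1 and 3 and the support condition follow. Property 2 holds because $w-\lambda$ vanishes on the curves $\xi t=j\pi$, $j\neq0$, and $\xi/\sin(\xi t)$ is smooth near $\xi=0$. ∎

### 4.3 The main estimate

Assume $\nu(\varepsilon)=O(\varepsilon^{2s})$, and fix an even $m>4s$. Let $\Pi_N$ be the Fourier multiplier $\chi(k/N)$, where $\chi\in C_c^\infty((-2,2))$ is even, $0\le\chi\le1$, and $\chi=1$ on $[-1,1]$. Put
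$$g=\Pi_Nh,\quad \sigma=g+g'',\quad r=h-g,\quad e_N=\|r''\|_2,\quad D_N=e_N+N^{-m}\|\sigma\|_{H^m}.$$

**Proposition 5.** *There is a constant $C$, independent of $\kappa$, such that for each $\kappa\in(0,\frac12]$ and all $N\ge N_0(\kappa)$,*
$$e_{N/\kappa^2}\le C\kappa^{m/2}D_N+CN^{-s}.$$

*Proof.* Put $\varepsilon=\kappa/N$. Below, $o(\cdot)$ refers to $N\to\infty$ with $\kappa$ fixed. Constants $C$ depend on neither $\kappa$ nor $N$, once $N\ge N_0(\kappa)$.

Since $h''$ is continuous, $\sigma\to\rho$ uniformly, and
$$\varepsilon^j\|\sigma^{(j)}\|_\infty=o(1)\quad(j\ge1),\qquad \varepsilon^{j-2}\|r^{(j)}\|_\infty=o(1)\quad(j=0,1,2).\tag{8}$$
Indeed, $\Pi_N$ is convolution with a rescaled even Schwartz kernel of integral one. So these quantities are bounded by a multiple of $\|h\|_{C^2}$, uniformly in $N$. They tend to zero for trigonometric polynomials, which are dense in $C^2$.

Since $r$ has only frequencies $|k|\ge N$, we also have
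$$\varepsilon^{j-2}\|r^{(j)}\|_2\le\kappa^{-2}e_N\qquad(j=0,1,2).\tag{9}$$

**Step 1: coordinates.** We use rescaled Lazutkin coordinates:
$$X(\varphi)=\varepsilon^{-1}\int_0^\varphi\sigma^{1/3},\qquad x=X(\psi),\qquad t=\varepsilon^{-1}\sigma(\psi)^{1/3}\delta .$$
Then
$$\varepsilon\partial_\delta=\sigma^{1/3}\partial_t,\qquad \varepsilon\partial_\psi=\sigma^{1/3}(\partial_x+o(1)\partial_t),\qquad dx\,dt=\varepsilon^{-2}\sigma^{2/3}d\psi\,d\delta\tag{10}$$
on the band $\mathcal B=\{t_0/2\le t\le5\}$.

Write $\nabla=(\partial_x,\partial_t)$. Let $\|\cdot\|$ be the $L^2$ norm for the measure $\varepsilon\,dx\,dt$ on $\mathcal B$. For functions of $x$ alone we use $\varepsilon\,dx=\sigma^{1/3}d\psi$, over one period. Write $u_1\simeq u_2$ if $u_1-u_2$ and $\nabla(u_1-u_2)$ tend to zero uniformly on $\mathcal B$. By (8),
$$X(\psi\pm\delta)\simeq x\pm t,\qquad \varepsilon^{-2}y_\sigma(\psi,\pm\delta)\simeq\sigma^{1/3}t^2,\qquad \varepsilon^{-2}(r\cos\delta\pm r'\sin\delta)\simeq0.\tag{11}$$

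Define a periodic function $V$ by $V(X(\psi))=\varepsilon^{-2}\sigma^{-1/3}r(\psi)$. By (8) and (9),
$$\|V\|_\infty=o(1),\quad \|V\|\le C\kappa^{-2}e_N,\quad \|r''-\sigma\,V''\circ X\|_2=o(1)e_N,\quad \|V''\|\le Ce_N.\tag{12}$$

**Step 2: the test function.** Let $\Phi(t)=\frac12\int_t^\infty w$. Let $f(\cdot,t)$ be obtained from $V$ by the Fourier multiplier $-\frac12B(t,\xi)$, where $\xi$ is the frequency in $x$.

On the space of lines put $Y=2\varepsilon^{-2}(g(\varphi)-p)$. On the strip $t_0/4\le(\sigma(\varphi)^{-1/3}Y)^{1/2}\le6$, define $\tau>0$ and $F$ by
$$\tau^2=\varepsilon^{-2}J(\varphi,\varepsilon^2Y)=\sigma^{-1/3}Y+\sum_{j\ge2}\varepsilon^{2j-2}a_jY^j,\qquad F=\Phi(\tau)+f(X(\varphi),\tau).$$
By (8), for $j\ge2$ the coefficients $\varepsilon^{2j-2}a_j$ and their $\varepsilon\partial_\varphi$-derivatives are $o(1)$. So $F$ is constant near each edge of the strip, and we extend it by these constants. By (12), $\|F_p\|_\infty\le C\varepsilon^{-2}$.

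By (1) and (8), at the lines $\ell^h(\psi,\pm\delta)$ the quantity $\sigma^{-1/3}Y$ equals $t^2+o(1)$ for bounded $t$. It is at least $t^2/C-o(1)$ everywhere. Thus $G$, $u$ and $\tilde u$ are supported in $\mathcal B$, where $\delta\le C\varepsilon$. Corollary 2, multiplied by $\varepsilon$, and (10) give
$$\|G_x\|^2-\|G_t\|^2\le o(1)\|\nabla G\|^2+C\varepsilon^{2s}.\tag{13}$$

**Step 3: linearization.** Put
$$\mathcal G(x,t)=w(t)V'(x)+f(x+t,t)-f(x-t,t).$$
We claim that
$$\|\nabla(G-\mathcal G)\|\le C\varepsilon^m\|\sigma\|_{H^m}+o(1)e_N\le C\kappa^mD_N.\tag{14}$$

For $0\le z\le1$, let $\tau_\pm^z$ be the value of $\tau$ at the line $\ell^{g+zr}(\psi,\pm\delta)$. At this line, (1) gives
$$\varepsilon^2Y=y_\sigma(\psi,\pm\delta)-2z(r\cos\delta\pm r'\sin\delta).$$
So (11) yields, at these lines and uniformly in $z$,
$$\tau^z_\pm\simeq t,\qquad \varepsilon^2\tau_p\simeq-\sigma^{-1/3}/t.\tag{15}$$
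Split $G$ into three terms.

*First term:* $G_1=\Phi(\tau_+^0)-\Phi(\tau_-^0)$. We have $(\tau_+^0)^2-(\tau_-^0)^2=\varepsilon^{-2}R$. So $G_1$ is $\varepsilon^{-2}R$ times a function that is bounded, together with its gradient, by $C$. By (7), $\|\nabla G_1\|\le C\varepsilon^m\|\sigma\|_{H^m}$.

*Second term:* $G_2=[\Phi(\tau_+^1)-\Phi(\tau_+^0)]-[\Phi(\tau_-^1)-\Phi(\tau_-^0)]$. Integrating in $z$ and using (15), the brackets equal
$$\varepsilon^{-2}(r\cos\delta\pm r'\sin\delta)\,c_\pm,\qquad c_\pm\simeq\sigma^{-1/3}w(t)/(2t).$$
Also $\varepsilon^{-1}\sin\delta\simeq\sigma^{-1/3}t$, and $V'=\varepsilon^{-1}\sigma^{-2/3}r'+n_0\varepsilon^{-2}r$ with $n_0\simeq0$. Therefore
$$G_2-wV'=n_1\varepsilon^{-2}r+n_2\varepsilon^{-1}r',\qquad n_1,n_2\simeq0 .$$
By (9), the gradient of this difference has norm $o(1)e_N$.

*Third term:* $G_3=f(X(\psi+\delta),\tau_+^1)-f(X(\psi-\delta),\tau_-^1)$. By Lemma 4(2), $f(\cdot,t)$ is the convolution of $V$ with a Schwartz kernel depending smoothly on $t$. So the first and second derivatives of $f$, at points whose first coordinate is within $6$ of $x$, are bounded by
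$$V^*(x)=C\int_{\mathbb R}\frac{|V(x-z)|}{1+z^2}\,dz,\qquad\text{where }\|V^*\|\le C\|V\|.$$
By (11), (15) and the chain rule, the gradient of $G_3-f(x+t,t)+f(x-t,t)$ is pointwise $o(1)V^*(x)$. By (12) its norm is $o(1)e_N$. This proves (14).

**Step 4: positivity.** The function $\mathcal G(\cdot,t)$ is obtained from $V$ by the multiplier
$$i\xi w-iB\sin(\xi t)=i\xi\lambda(t,\xi).$$
Write $V=V_{\rm lo}+V_{\rm hi}$, with frequencies $|\xi|\le\xi_1$ and $|\xi|>\xi_1$ respectively. Parseval and Lemma 4 give
$$\|\nabla\mathcal G\|\le C\|V''\|\le Ce_N,\qquad \|\mathcal G_x\|^2-\|\mathcal G_t\|^2\ge c_0\|V_{\rm hi}''\|^2 .$$
Comparing with (13) by means of (14), we get
$$\|V_{\rm hi}''\|^2\le C\kappa^mD_N^2+C\varepsilon^{2s}.$$

**Step 5: back to $\psi$.** Put $U=\sigma\,V_{\rm lo}''\circ X$. By (12) and Step 4,
$$\|r''-U\|_2\le C\kappa^{m/2}D_N+CN^{-s}.$$
Since $\|V_{\rm lo}^{(2+j)}\|\le\xi_1^j\|V''\|$, the chain rule and (8) give $\|U^{(m)}\|_2\le C\varepsilon^{-m}e_N$.

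Let $N'=N/\kappa^2$. Then $N'\ge2N$, so $(1-\Pi_{N'})h''=(1-\Pi_{N'})r''$. Also $N'\varepsilon=1/\kappa$. Hence
$$e_{N'}\le\|r''-U\|_2+N'^{-m}\|U^{(m)}\|_2\le C\kappa^{m/2}D_N+CN^{-s}.\qquad∎$$

### 4.4 Iteration

Let $n$ and $N$ range over powers of $2$, and put $M_N=1+\max_{n\le N}n^se_n$. The part of $h''$ with frequencies $2n<|k|\le4n$ has $L^2$ norm at most $e_n$. Therefore
$$\|\sigma\|_{H^m}\le C+C\sum_{n\le N}n^me_n\le CN^{m-s}M_N,$$
and so $N^sD_N\le CM_N$.

Take $K=\kappa^{-2}$ to be a power of $2$. For all large $N$, Proposition 5 gives
$$(KN)^se_{KN}\le CK^{s-m/4}M_N+CK^s .$$
Since $m>4s$ and $C$ is independent of $K$, we can fix $K$ with $CK^{s-m/4}\le\frac12$. Then $M_N$ is bounded. So $e_N=O(N^{-s})$, and $\rho\in H^{s'}$ for all $s'<s$. ∎

## 5. Proof of Theorem C

### Part 1

By Theorem B, $\gamma$ is $C^\infty$. Since $\mathcal M$ is closed, it contains a collar. By Lazutkin's theorem [L], a $C^\infty$ table has invariant curves in every collar. Fix one, $\Gamma$, with map $\phi$, such that the open annulus $\mathcal U$ between $\{\delta=0\}$ and $\Gamma$ lies in $\mathcal M$.

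It remains to build the foliation required by Theorem O. We adapt the known passage from absence of conjugate points to $C^0$-integrability (cf. [AABZ]).

*(a) No conjugate points.* Suppose $\partial q_n/\partial p_0=0$ somewhere in $\mathcal U$, with $n\ge1$. Extend $u_j=\partial q_j/\partial p_0$, $0\le j\le n$, by zero. The semidefinite form (2) vanishes on this sequence, so the sequence lies in its kernel. The kernel equation at $j=0$ gives $u_1=0$, contrary to the twist condition. So along each segment $\mathcal U\cap\{\varphi=q_0\}$, the function $q_n$ is strictly monotone, with range $(q_0,\phi^n(q_0))$.

*(b) Orbit segments in $\mathcal U$ are maximizing.* Maximize $\sum S(q_j,q_{j+1})$ over sequences with the endpoints of the given segment and with steps in $[0,2\pi]$. Both $S_2(q_{j-1},q_j)$ and $-S_1(q_j,q_{j+1})$ lie in $[-h(q_j+\pi),h(q_j)]$. The upper value occurs exactly for step $0$, and the lower exactly for step $2\pi$. So if an extreme step is adjacent to a different step, an admissible move of their common point increases the action.

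A maximizer therefore has no extreme steps, and it is an orbit segment. It lies in $\mathcal U$ because $q_n<\phi^n(q_0)$. By (a) it is the given segment.

*(c) Periodic curves.* Let $k/n$ be positive and less than the rotation number of $\Gamma$. Let $W(q)$ be the action of the unique $n$-step segment in $\mathcal U$ from $q$ to $q+2\pi k$. It is periodic and $C^1$, with $W'=p_n-p_0$. So its maximum and its minimum both give periodic orbits.

These two orbits have equal action. Otherwise we could replace a long piece of one by a piece of the other, at bounded cost, contradicting (b). Thus $W$ is constant, and the initial points of the segments form an invariant curve $\Gamma_{k/n}$ of periodic points.

*(d) The foliation.* The curves $\Gamma_{k/n}$ are 1-Lipschitz graphs over $\psi$, ordered by rotation number. For any $\omega$ in the same range, their limits as $k/n\to\omega$ from either side are invariant curves of rotation number $\omega$. By (F2) these limits coincide. We obtain a continuous, strictly monotone family $\Gamma_\omega$. As $\omega\to0$ it eventually lies below each of Lazutkin's curves, so it tends to the boundary. Theorem O now applies. ∎

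### Part 2

Here a convex caustic is a compact convex set in the interior of the curve whose support function $k$ has an invariant graph $\{p=k(\varphi)\}$. Continuity and convergence refer to the Hausdorff metric. By the intermediate value theorem, every line in some collar lies on one of these graphs. By Part 1 it suffices to show that $h\in C^2$ and $\rho>0$.

Strict convexity gives $h\in C^1$. Fix a caustic. The angle of reflection $b(\psi)$ along it is positive and Lipschitz, because $\psi\pm b(\psi)$ are increasing. We have
$$k(\psi\pm b)=h\cos b\pm h'\sin b .$$
Subtracting these equations shows that $h'$ is Lipschitz. Differentiating them gives, almost everywhere,
$$(1\pm b')\,l_\pm=\rho\sin b,\qquad l_\pm=\pm\big(k'(\psi\pm b)-h'\cos b\big)+h\sin b,$$
where $k'$ is the right derivative. The $l_\pm$ are distances from the reflection point to points of contact with the caustic, so they lie between positive constants. They have bounded variation, because $k'$ does. Adding, we get the mirror equation
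$$\rho\,\sin b\,\big(l_+^{-1}+l_-^{-1}\big)=2.$$
So $\rho$ agrees almost everywhere with a function of bounded variation lying between positive constants.

It remains to exclude jumps, an obstruction that goes back to Hubacher [Hub]. Let $\rho_\pm$ be the one-sided limits of $\rho$ at a point, say $\psi=0$. By (1), a chord $(p,\varphi)$ with angles $\delta,\delta'$ at its two ends satisfies
$$\int_0^\delta\rho(\varphi-z)\sin z\,dz=\int_0^{\delta'}\rho(\varphi+z)\sin z\,dz=h(\varphi)-p.\tag{16}$$
Let the caustic tend to $\gamma$, so that all angles tend to zero. Compare two orbits tangent to it.

The first reflects at $\psi_0=0$ with angle $\eta$. By (16), its reflection points satisfy $\psi_j\sim2j\eta$ for each fixed $j\ne0$.

The second contains the chord with $\varphi=0$, whose ends are at $-\eta_-$ and $\eta_+$. By (16), $\rho_-\eta_-^2\sim\rho_+\eta_+^2$. Its $j$-th reflection point to the right of $0$ is asymptotic to $(2j-1)\eta_+$, and lies between $\psi_{j-1}$ and $\psi_j$ by monotonicity. Since $j$ is arbitrary, $\eta_+\sim\eta$. Likewise $\eta_-\sim\eta$.

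Hence $\rho_-=\rho_+$. So $\rho$ is continuous and positive, and Part 1 applies. ∎

## References

- [AABZ] M. Arcostanzo, M.-C. Arnaud, P. Bolle, M. Zavidovique, *Tonelli Hamiltonians without conjugate points and $C^0$ integrability*, Math. Z. 280 (2015).
- [Ba] V. Bangert, *Mather sets for twist maps and geodesics on tori*, Dynamics Reported 1 (1988).
- [B1] M. Bialy, *Convex billiards and a theorem by E. Hopf*, Math. Z. 214 (1993).
- [B2] M. Bialy, *Effective rigidity away from the boundary for centrally-symmetric billiards*, arXiv:2209.12743.
- [BM] M. Bialy, A. E. Mironov, *The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables*, Ann. of Math. 196 (2022), 389–413.
- [BT] M. Bialy, D. Tsodikovich, *Locally maximising orbits for the non-standard generating function of convex billiards and applications*, Nonlinearity 36 (2023).
- [Hua] G. Huang, *Interior caustics and rigidity near noncircular ellipses*, arXiv:2610.24848.
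- [Hub] A. Hubacher, *Instability of the boundary in the billiard ball problem*, Comm. Math. Phys. 108 (1987).
- [I] N. Innami, *Geometry of geodesics for convex billiards and circular billiards*, Nihonkai Math. J. 13 (2002).
- [L] V. F. Lazutkin, *The existence of caustics for a billiard problem in a convex domain*, Math. USSR Izv. 7 (1973).
- [MM] S. Marvizi, R. Melrose, *Spectral invariants of convex planar regions*, J. Differential Geom. 17 (1982).
- [O1] OpenAI, *Continuous phase foliations create analytic caustic collars*, preprint, 24 September 2026, github.com/openai/math, result 147.
- [O2] OpenAI, *Rigidity of smooth billiards with a continuous caustic collar*, preprint, same date and repository.
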